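\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Red}{\mathrm{Red}}
\newcommand{\Deg}{\mathrm{Deg}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Pk}{\mathcal{P}}
\newcommand{\Hk}{\mathcal{H}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\ft}{\boldsymbol{\pi}}
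\newcommand{\wo}{w_\circ}

\begin{document}

\title{Noncrossing Coxeter--Catalan Combinatorics Beyond the Coprime Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the noncrossing Catalan and parking objects of Galashin--Lam--Trinh--Williams for every power of a Coxeter word, coprime to the Coxeter number or not, and more generally for every periodic word in a finite Coxeter group. The Catalan count factors over the eigenvalues of the underlying group element. The proof locates zeros of the Hecke algebra trace on fractional powers of the full twist, and uses neither the classification nor the exotic Fourier transform. We extend the underlying trace formula to all complex reflection groups.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Rational $W$-Catalan numbers and Deograms}

Let $W$ be an irreducible finite Coxeter group with rank $r$, Coxeter number $h$, degrees $d_i$, and exponents $e_i=d_i-1$. Each positive integer $p$ coprime to $h$ has a \emph{rational $W$-Catalan number}
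\[
\Cat_p(W)\coloneqq\prod_{i=1}^r\frac{p+(pe_i\bmod h)}{d_i}.
\]
Galashin, Lam, Trinh, and Williams \cite{GLTW} found noncrossing objects with this cardinality. Their definition makes sense for any word in any finite Coxeter group. We assume irreducibility only when $h$ or Coxeter words are mentioned.

Let $S\subseteq T\subseteq W$ be the sets of simple reflections and of all reflections, and let $\ell_T$ be reflection length. Fix a word $\w=(s_1,\dots,s_n)\in S^n$ with product $w$. A \emph{subword} is a sequence $\bu=(u_1,\dots,u_n)$ with $u_i\in\{s_i,e\}$. Put $u_{(i)}=u_1\cdots u_i$, and call $i$ a \emph{skip} if $u_i=e$. We call $\bu$ an \emph{$e$-subword} if $u_{(n)}=e$. For $v\in W$, we call it \emph{$v$-distinguished} if $vu_{(i-1)}s_i>vu_{(i-1)}$ at every skip $i$. An $e$-subword has at least $\ell_T(w)$ skips.

\begin{definition}[\cite{GLTW}]
Let $\M^{(v)}_{e,\w}$ be the set of $v$-distinguished $e$-subwords of $\w$ with exactly $\ell_T(w)$ skips. The sets of \emph{maximal $\w$-Deograms} and of \emph{parking objects} are
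\[
\M_{e,\w}\coloneqq\M^{(e)}_{e,\w}\quad\text{and}\quad \Pk_{e,\w}\coloneqq\bigsqcup_{v\in W}\M^{(v)}_{e,\w}.
\]
\end{definition}

Let $\bc$ be a \emph{Coxeter word}, that is, an ordering of $S$, with product $c$. Theorems 1.4 and 1.8 of \cite{GLTW} state that
\begin{equation}\label{eq:GLTW}
|\M_{e,\bc^p}|=\Cat_p(W)\quad\text{and}\quad|\Pk_{e,\bc^p}|=p^r\qquad\text{if }\gcd(p,h)=1.
\end{equation}
Since then, Miller \cite{Mil} has extended the underlying trace identity to spetsial complex reflection groups, Trinh and Williams \cite{TW} have interpolated between the two counts, and Defant and Williams \cite{DW} have derived reflection subword models. Two limitations have remained:
\begin{enumerate}
\item The Catalan product formulas in these works concern the words $\bc^p$ with $p$ coprime to $h$.
\item The proof of \eqref{eq:GLTW} uses properties of Lusztig's exotic Fourier transform that are verified case by case; see \cite[Section 6.5]{GLTW}. (For noncrossing partitions and their Fuss analogues, a different type-independent argument is due to Douvropoulos and Josuat-Verg\`es \cite{DJV}.)
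\end{enumerate}
This paper removes both.

\subsection{Periodic words}

Let $\ft$ be the full twist in the braid group $B$ of $W$. A braid $\beta$, or a word representing it, is \emph{periodic of slope $\nu=p/m$} if $\beta^m=\ft^p$ with $m\geq1$. Since $\bc^h=\ft$ \cite{BS}, the word $\bc^p$ is periodic of slope $p/h$ for every $p$. There are many other periodic words: any regular number of $W$, such as $20$ or $24$ in type $E_8$, occurs as the denominator of a slope.

Let $V$ be the complexified reflection representation. For $w\in W$, let $k=\operatorname{codim}V^w$, which equals $\ell_T(w)$ by Carter's lemma \cite{Car}. Write the eigenvalues of $w$ other than $1$, with multiplicity, as
\[
e^{-2\pi i\theta_1},\dots,e^{-2\pi i\theta_k},\qquad 0<\theta_j<1.
\]
Let $\Red(w)\coloneqq\{(t_1,\dots,t_k)\in T^k\mid t_1\cdots t_k=w\}$, and set
\begin{equation}\label{eq:Z}
Z_w(x)\coloneqq\frac{|\Red(w)|}{k!}\prod_{j=1}^k(x+\theta_j).
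\end{equation}

\begin{theorem}\label{thm:main}
For any finite Coxeter group $W$ and any periodic word $\w$ with slope $\nu$ and product $w$, we have
\[
|\M_{e,\w}|=\frac{|\Red(w)|}{k!}\prod_{j=1}^k(\nu+\theta_j)
\qquad\text{and}\qquad
|\Pk_{e,\w}|=\frac{|\Red(w)|}{k!}\,|W|\,\nu^k.
\]
\end{theorem}

\begin{corollary}\label{cor:allp}
Let $p$ be any positive integer, $d=\gcd(p,h)$, and $I=\{i\mid pe_i\not\equiv0\bmod h\}$. Then
\[
|\M_{e,\bc^p}|=|\M_{e,\bc^d}|\prod_{i\in I}\frac{p+(pe_i\bmod h)}{d+(de_i\bmod h)}
\qquad\text{and}\qquad
|\Pk_{e,\bc^p}|=|\Pk_{e,\bc^d}|\left(\frac pd\right)^{|I|}.
\]
\end{corollary}

The sets $\M_{e,\bc}$ and $\Pk_{e,\bc}$ are singletons, so the case $d=1$ is \eqref{eq:GLTW}. No step in the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:allp}, including the results quoted, depends on the classification. If $\w$ is not periodic, the product formula can fail (Example \ref{ex:nonperiodic}). Theorem \ref{thm:allwords} expresses $|\M_{e,\w}|$ through the polynomials \eqref{eq:Z} for every word.

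\subsection{Reflection subgroups}

Put $t_i=s_1\cdots s_{i-1}s_is_{i-1}\cdots s_1$, and let $W_\bu$ be the group generated by the $t_i$ as $i$ runs over the skips of $\bu$. Beyond the coprime case this group can vary with $\bu$, and the product formula holds for each group separately.

\begin{theorem}\label{thm:subgroup}
In the setting of Theorem \ref{thm:main}, let $W'\subseteq W$ be a reflection subgroup, and let $\Red(w,W')$ consist of the tuples in $\Red(w)$ that generate $W'$. Then
\[
|\{\bu\in\M_{e,\w}\mid W_\bu=W'\}|=\frac{|\Red(w,W')|}{k!}\prod_{j=1}^k(\nu+\theta_j).
\]
\end{theorem}

For regular quasi-Coxeter $w$, the numbers $|\Red(w)|$ are related to Frobenius manifolds in \cite{DLM}. Theorem \ref{thm:subgroup} computes them from a count of Deograms.

\subsection{$q$-Deformations and zeros of the trace}

All of these counts come from one vanishing statement. Let $\Deg_\chi(q)$ be the generic degree of an irreducible character $\chi$ of $W$, and let $\operatorname{c}(\chi)=\sum_{t\in T}\chi(t)/\chi(e)$. In terms of characters, Theorem \ref{thm:zeros} says the following. If \emph{any} element $g\in W$ has the eigenvalue $e^{2\pi i\theta}$ with multiplicity $a$, where $0<\theta<1$, then
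\[
x\longmapsto\sum_\chi\chi(g)\Deg_\chi(q)\,q^{x\operatorname{c}(\chi)}
\]
vanishes to order at least $a$ at $x=\theta$. The leading term of this function at $q=1$ is a polynomial of degree $\ell_T(g)$ in $x$, and we have just listed all of its roots. Nonregular $g$ are needed even when $w$ is regular, because they account for the multiple roots.

Let $R^{(v)}_{e,\w}(q)$ be the sum of $(q-1)^{j}q^{(n-j)/2}$ over all $v$-distinguished $e$-subwords of $\w$, where $j$ is the number of skips. Let $R_{e,\w}=R^{(e)}_{e,\w}$ and $[a]_q=1+q+\dots+q^{a-1}$.

\begin{theorem}\label{thm:q}
In the setting of Corollary \ref{cor:allp}, there is a polynomial $G(z)$ over $\C[q^{\pm1}]$ of degree $dr-|I|$, depending on $p$ only modulo $h$, such that
\[
R_{e,\bc^p}(q)=\frac{G(q^{p/d})}{[d_1]_q\cdots[d_r]_q}\prod_{i\in I}\left(q^{(p+(pe_i\bmod h))/d}-1\right).
\]
If $d=1$, then $G=1$.
\end{theorem}

The case $d=1$ is \cite[Theorem 1.9(1)]{GLTW}. For $d>1$, a formula as a ratio of $q$-numbers is impossible in general (Example \ref{ex:noq}). Unlike the results above, Theorem \ref{thm:q} uses the fact that generic degrees are polynomials in $q$, whose standard proof inspects the noncrystallographic types.

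\subsection{Complex reflection groups}

Periodic braids and the polynomials \eqref{eq:Z} make sense for any finite complex reflection group, still with $k=\operatorname{codim}V^w$. Let $\tau$ be the canonical trace, in the sense of Brou\'e--Malle--Michel \cite{BMM}, on its one-parameter Hecke algebra. The definitions are recalled in Sections \ref{sec:hecke} and \ref{sec:complex}.

\begin{theorem}\label{thm:complex}
Let $W$ be any finite complex reflection group, and let $\beta$ be a periodic braid with slope $\nu$ and image $w\in W$. Then
\[
\lim_{q\to1}(1-q)^{-k}\,\tau(T_\beta^{-1})=Z_w(\nu).
\]
In particular, suppose that $W$ is irreducible and well-generated, that $\bc$ is an $h$th root of $\ft$ lifting an $e^{2\pi i/h}$-regular element, and that $p>0$ is coprime to $h$. Then the limit for $\beta=\bc^p$ is $\Cat_p(W)$.
\end{theorem}

For spetsial groups, the last assertion follows from Miller's identity \cite{Mil}, which holds for all $q$. That identity does not extend to all well-generated groups (Remark \ref{rmk:G5}).

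\begin{remark}
Several ingredients are borrowed. The evaluation of characters on roots of the full twist is due to Springer and Brou\'e--Michel \cite{BM}. Its use in counting reflection factorizations is due to Michel \cite{Mic} and Douvropoulos \cite{Dou}, and our parking count is a direct application of their idea. Braids obtained by rotating a nonregular eigenvector appear in work of He--Nie \cite{HN} and Digne--Michel \cite{DM}. The connection in Section \ref{sec:complex} is a form of the eigenvalue problem for Dunkl operators \cite{DO}, and our use of it is close in spirit to \cite{Gri}. The main new step is Theorem \ref{thm:zeros}.
\end{remark}

\subsection{Future work}

We do not construct noncrossing objects for complex reflection groups; Theorem \ref{thm:complex} only predicts their number. We also do not treat the $(q,t)$-analogues proposed in \cite{GLTW}. For Weyl groups, it would be interesting to find nonnesting objects counted by $Z_w(\nu)$.

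\section{Examples}

Before the proofs, we evaluate the formula in several families and mark its limits.

\begin{example}
Let $W=\mathfrak S_n$, and write $n=da$ and $p=db$ with $a,b$ coprime. Then $c^p$ has $d$ cycles of length $a$, so $|\Red(c^p)|/k!=(a^{a-2}/(a-1)!)^d$. Each $j/a$ with $0<j<a$ occurs $d$ times among the $\theta$'s. Hence
\[
|\M_{e,\bc^p}|=\left(\frac1{a+b}\binom{a+b}{a}\right)^d.
\]
\end{example}

\begin{example}
An $e$-subword of $\bc^2$ uses the same commuting set of letters in both copies of $\bc$, and it is automatically distinguished. So $|\M_{e,\bc^2}|$ is the number of independent sets of maximum size in the Coxeter graph. This is $3$ for $F_4$ and $7$ for $E_8$. For $p=2b$ with $\gcd(p,h)=2$, the number of maximal $\bc^p$-Deograms is therefore
\[
\frac{(b+1)^2(b+5)^2}{48}\ \text{ in type }F_4,\qquad
7\prod_{j\in\{1,2,4,7,8,11,13,14\}}\frac{b+j}{1+j}\ \text{ in type }E_8.
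\]
\end{example}

\begin{example}
Let $W$ have type $B_n$, and let $p=(2j-1)n$, so that $c^p=-1$. The elements of $\Red(-1)$ are the ordered $n$-tuples of mutually orthogonal reflections. Unordered, these correspond to the involutions in $\mathfrak S_n$. If $i_n$ is the number of involutions, including the identity, then $|\M_{e,\bc^p}|=i_nj^n$. As $i_8=4\cdot191$, the constant in Corollary \ref{cor:allp} need not be a product of small factors.
\end{example}

\begin{example}\label{ex:nonperiodic}
In $\mathfrak S_3$, the word $(s_1,s_1,s_1,s_2,s_2,s_2)$ has four maximal Deograms. But $Z_w(x)=\frac32(x+\frac13)(x+\frac23)$ does not equal $4$ at any rational $x$.
\end{example}

\begin{example}\label{ex:noq}
In $\mathfrak S_3$, we have
\[
R_{e,\bc^3}(q)=q^6-2q^5+2q^4-q^3+2q^2-2q+1=q^3f(q+q^{-1}),
\]
where $f(x)=x^3-2x^2-x+3$ has discriminant $-31$. So $R_{e,\bc^3}$ has roots off the unit circle and is not a ratio of products of $q$-numbers.
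\end{example}

\section{Reflection Groups and Braids}\label{sec:braids}

Unless we specify a Coxeter group, $W$ is now any finite group generated by unitary reflections of a Hermitian space $V$. For each reflecting hyperplane $H$, let $W_H$ be its pointwise stabilizer, $e_H=|W_H|$, and $\alpha_H$ a linear form with kernel $H$. Let $X\subseteq V$ be the complement of these hyperplanes.

\subsection{Paths and words}\label{sec:reading}

Fix $y\in X$. The \emph{braid group} $B=\pi_1(X/W)$ consists of homotopy classes of paths $\gamma:[0,1]\to X$ from $y$ to a point $gy$, and $g\in W$ is the \emph{image} of $\gamma$. The product $\gamma\gamma'$ is $\gamma$ followed by $g\gamma'$. The \emph{full twist} $\ft$ is the central element $\sigma\mapsto e^{2\pi i\sigma}y$. Moving $y$ along a path in $X$ preserves $\ft$ and the map $B\to W$. Conjugacy classes in $B$ are free homotopy classes of loops in $X/W$. We take all paths piecewise smooth.

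Suppose that $W$ is a Coxeter group with open fundamental chamber $C$, and that $\re y\in C$. The real part of a generic path $\gamma$ crosses the hyperplanes one at a time. Record a crossing of $H$ from $uC$ to $usC$ as $\bs$ if $\arg\alpha_H(\gamma)$ is increasing there, and as $\bs^{-1}$ otherwise. This identifies $B$ with the Artin group of $W$ \cite{Bri}. A positive rotation of $y$ through an angle at most $\pi$ crosses each hyperplane at most once, so it records a reduced word. In particular, $\ft$ is the square of the lift of the longest element $\wo$.

\subsection{Local rotations}

Fix $y_0\in V\setminus\{0\}$, possibly on some hyperplanes. Let $U$ be an open ball centered at $y_0$ that meets only hyperplanes containing $y_0$, and take the base point $y$ in $U\cap X$.

\begin{definition}
For $\phi\in\R$, let $B_\phi$ be the set of braids whose image $g$ satisfies $gy_0=e^{2\pi i\phi}y_0$, and that are represented by a path $\sigma\mapsto e^{2\pi i\phi\sigma}\xi(\sigma)$ with $\xi$ a path in $U\cap X$. We call these \emph{local rotations by $\phi$}.
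\end{definition}

\begin{lemma}\label{lem:local}
\leavevmode
\begin{enumerate}
\item Every $g\in W$ with $gy_0=e^{2\pi i\phi}y_0$ is the image of an element of $B_\phi$.
\item We have $B_\phi B_\psi\subseteq B_{\phi+\psi}$, and $\ft^j\in B_j$ for $j\in\Z$. Moving $y$ within $U\cap X$ preserves the sets $B_\phi$.
\item Replacing $\xi$ by $y_0+\epsilon(\xi-y_0)$, where $0<\epsilon\leq1$, preserves the free homotopy class of a local rotation.
\end{enumerate}
\end{lemma}

\begin{proof}
The unitary map $\tilde g=e^{-2\pi i\phi}g$ fixes $y_0$ and preserves the connected set $U\cap X$. For (1), take any $\xi$ from $y$ to $\tilde gy$. For (2), follow $\xi$ by $\tilde g\xi'$ and homotope the total phase to a linear function. A change of base point is absorbed into $\xi$ in the same way. For (3), the contraction preserves $U\cap X$ and commutes with $\tilde g$.
\end{proof}

\section{The Hecke Algebra}\label{sec:hecke}

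\subsection{Preliminaries}

Let $A=\C[q^{\pm1}]$. The \emph{Hecke algebra} $\Hk$ is the quotient of $A[B]$ by the relations
\begin{equation}\label{eq:hecke}
(\bs-q)(1+\bs+\dots+\bs^{e_H-1})=0,
\end{equation}
where $\bs$ runs over the generators of monodromy, which turn by $2\pi/e_H$ around a hyperplane $H$. Write $T_\beta$ for the image of $\beta\in B$. The algebra $\Hk$ is free of rank $|W|$ over $A$ and becomes $\C[W]$ at $q=1$. This is classical for Coxeter groups; in general, see \cite{BMR,Eti}.

\subsection{$R$-polynomials via the trace}

Let $W$ be a Coxeter group and $N=|T|$. Let $\tau:\Hk\to A$ extract the coefficient of $T_e$ in the standard basis $\{T_u\}$. It is a trace, and $\tau(T_uT_v)=q^{\ell(u)}\delta_{uv,e}$ \cite[Section 8.1]{GP}. The basis $\bar T_u\coloneqq T_{u^{-1}}^{-1}$ satisfies
\[
\bar T_uT_s=\begin{cases}\bar T_{us}&\text{if }us<u,\\ q\bar T_{us}+(q-1)\bar T_u&\text{if }us>u.\end{cases}
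\]
A closed walk has as many steps up as down. So, as in \cite[Section 5]{GLTW}, the coefficient of $\bar T_v$ in $\bar T_vT_\w$ is $R^{(v)}_{e,\w}(q)$. Since $T_{\wo}=T_{\wo u}T_{u^{-1}}$, we also have
\begin{equation}\label{eq:kalman}
\tau(T_{\ft}\bar T_u)=\tau(T_{\wo}T_{\wo u})=q^N\delta_{u,e};
\end{equation}
compare \cite{Kal}. If $\operatorname{tr}_{\mathrm{reg}}$ denotes the trace of right multiplication on $\Hk$, it follows that
\begin{equation}\label{eq:R}
R_{e,\w}(q)=q^{-N}\tau(T_{\ft}T_\w)\quad\text{and}\quad\sum_{v\in W}R^{(v)}_{e,\w}(q)=\operatorname{tr}_{\mathrm{reg}}(T_\w).
\end{equation}
By definition, with $k=\ell_T(w)$,
\begin{equation}\label{eq:limit}
|\M^{(v)}_{e,\w}|=\lim_{q\to1}(q-1)^{-k}R^{(v)}_{e,\w}(q).
\end{equation}

\subsection{Periodic elements}\label{sec:periodic}

Return to general $W$. Put $q=e^\hbar$ and $\widehat\Hk=\C[[\hbar]]\otimes_A\Hk$. Lifting matrix units from the semisimple algebra $\C[W]$ gives an isomorphism
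\begin{equation}\label{eq:iso}
\widehat\Hk\simeq\C[W][[\hbar]]
\end{equation}
that is the identity modulo $\hbar$. We fix any such isomorphism, and so regard $W$ as a subgroup of $\widehat\Hk^\times$. Set
\[
\Omega_H=\sum_{t\in W_H}t,\qquad\Omega=\sum_H\Omega_H,\qquad q^{x\Omega}=\exp(\hbar x\Omega).
\]
The element $\Omega$ is central and differs from $\sum_{t\in T}t$ by a constant. It acts on the irreducible representation with character $\chi$ by an algebraic integer $a_\chi$. Since $\chi(\Omega_H)/e_H$ is the dimension of the $W_H$-invariants, $a_\chi$ is an integer between $0$ and $\sum_He_H$, and only the trivial character attains the upper bound.

\begin{lemma}[cf.\ \cite{BM}]\label{lem:periodic}
\leavevmode
\begin{enumerate}
\item We have $T_{\ft}=q^\Omega$.
\item If $Y\in\widehat\Hk$ has finite order and $Y\equiv g\in W$ modulo $\hbar$, then $Y$ is conjugate to $g$.
\item If $\beta$ is periodic with slope $\nu$ and image $w$, then $T_\beta$ is conjugate to $wq^{\nu\Omega}$.
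\end{enumerate}
\end{lemma}

\begin{proof}
(1) In the representation $\chi$, the central element $T_{\ft}$ acts by a scalar congruent to $1$. In the abelianization of $B$, we have $\ft=\prod_H\bs_H^{e_H}$, with one generator of monodromy for each $H$ \cite[Section 2]{BMR}. The eigenvalue $q$ of $T_{\bs_H}$ has multiplicity $\chi(\Omega_H)/e_H$, as we see by setting $\hbar=0$. Its other eigenvalues are $e_H$th roots of unity. Hence $\det T_{\ft}=q^{\chi(\Omega)}$, and the scalar is $q^{a_\chi}$.

(2) If $Y^m=1$, then $g^m=e$, and $u=\frac1m\sum_{j=0}^{m-1}Y^jg^{-j}$ satisfies $u\equiv1$ and $Yu=ug$.

(3) By (1), we can apply (2) to $Y=T_\beta q^{-\nu\Omega}$.
\end{proof}

Let $[e]a$ denote the coefficient of $e$ in $a\in\C[W]$. A product of $j$ reflections fixes a subspace of codimension at most $j$. So for $g\in W$ and $k=\operatorname{codim}V^g$,
\begin{equation}\label{eq:red}
[e](g\Omega^j)=0\quad\text{for }j<k,\qquad[e](g\Omega^k)=|\Red(g)|.
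\end{equation}

\section{Zeros of the Trace}\label{sec:zeros}

In this section $\tau$ is the trace above if $W$ is a Coxeter group, and the canonical trace in general. Apart from the next proposition, we use only that $\tau$ is a trace that reduces to $[e]$ at $q=1$.

\begin{proposition}\label{prop:kill}
If $\beta$ is a local rotation by $\phi$ with $0<\phi<1$, then $\tau(T_\beta)=0$.
\end{proposition}

\begin{proof}[Proof for Coxeter groups]
The value $\tau(T_\beta)$ depends only on the free homotopy class of $\beta$. Multiplying the whole path by a generic phase, we may assume that $y_0$ and $\re y_0$ lie on the same hyperplanes. Translating by $W$, we may assume that $\re y_0\in\overline C$. Its stabilizer is then a standard parabolic subgroup $W_J$, which also fixes $y_0$. The image $g$ of $\beta$ does not fix $y_0$, so $e\notin gW_J$.

By Lemma \ref{lem:local}, we may shrink $U$ until $\re U$ meets only the hyperplanes of $W_J$, and take $y\in U$ generic with $\re y\in C$. The braid $\beta$ is the rotation of $y$ through $2\pi\phi$, followed by a path in $e^{2\pi i\phi}U=gU$. The real part of this second path visits only chambers $uC$ with $u\in gW_J$. So it records only letters $\bs^{\pm1}$ with $s\in J$, and the rotation ends in a chamber $vC$ with $v\in gW_J$.

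Let $\Hk_J$ be the subalgebra generated by the $T_s$ with $s\in J$. If $\phi\leq\frac12$, the rotation records a reduced word for $v$. Then $T_\beta\in T_v\Hk_J$ lies in the span of $\{T_u\mid u\in gW_J\}$, on which $\tau$ vanishes.

If $\phi>\frac12$, the rotation is $\ft$ followed by a negative rotation through an angle less than $\pi$. Then $T_\beta\in T_{\ft}\bar T_v\Hk_J$ lies in the span of $\{T_{\ft}\bar T_u\mid u\in gW_J\}$, on which $\tau$ vanishes by \eqref{eq:kalman}.
\end{proof}

The general case is proved in Section \ref{sec:complex}. For $g\in W$, define
\[
\Phi_g(x)\coloneqq\tau\left(gq^{(x+1)\Omega}\right)\in\C[x][[\hbar]].
\]

\begin{theorem}\label{thm:zeros}
Suppose that $g\in W$ has the eigenvalue $e^{-2\pi i\theta}$ with multiplicity $a\geq1$, where $0<\theta<1$. Then $\Phi_g(x)$ vanishes to order at least $a$ at $x=-\theta$.
\end{theorem}

\begin{proof}
We first show that $\Phi_g(-\theta)=0$. Put $\phi=1-\theta$, and choose $y_0\neq0$ with $gy_0=e^{2\pi i\phi}y_0$. Let $m$ be the order of $g$, so that $m\phi\in\Z$. By Lemma \ref{lem:local}, there is a lift $\rho\in B_\phi$ of $g$, and $\eta\coloneqq\rho^m\ft^{-m\phi}$ lies in $B_0$. Hence $\rho\eta^j\in B_\phi$ for all $j\geq0$, and Proposition \ref{prop:kill} gives
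\begin{equation}\label{eq:kill}
\tau(T_\rho T_\eta^j)=0\qquad\text{for all }j\geq0.
\end{equation}
The image of $\eta$ in $W$ is trivial, so $T_\eta\equiv1$ modulo $\hbar$. Therefore
\[
T_\eta^{-1/m}\coloneqq\sum_{j\geq0}\binom{-1/m}{j}(T_\eta-1)^j
\]
converges in $\widehat\Hk$. It commutes with $T_\rho$. The element $Y=T_\rho T_\eta^{-1/m}q^{-\phi\Omega}$ satisfies $Y^m=1$ and $Y\equiv g$, so it is conjugate to $g$ by Lemma \ref{lem:periodic}. As $\Omega$ is central, \eqref{eq:kill} gives
\[
\Phi_g(-\theta)=\tau(Yq^{\phi\Omega})=\tau(T_\rho T_\eta^{-1/m})=0.
\]

Now let $j<a$. The $j$th derivative of $\Phi_g$ at $-\theta$ is $\hbar^j\tau(g\Omega^jq^{\phi\Omega})$. This is a linear combination of the values $\Phi_{gu}(-\theta)$, where $u$ is a product of at most $j$ reflections. The space $V^u$ has codimension less than $a$, so it meets the $e^{-2\pi i\theta}$-eigenspace of $g$ nontrivially. Thus $gu$ also has the eigenvalue $e^{-2\pi i\theta}$, and $\Phi_{gu}(-\theta)=0$ by the first part.
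\end{proof}

\begin{corollary}\label{cor:leading}
For all $g\in W$, we have $\Phi_g(x)=\hbar^kZ_g(x)+O(\hbar^{k+1})$, where $k=\operatorname{codim}V^g$.
\end{corollary}

\begin{proof}
The coefficient of $\hbar^j$ in $\Phi_g(x)$ is a polynomial of degree at most $j$, in which $x^j$ has coefficient $[e](g\Omega^j)/j!$. By Theorem \ref{thm:zeros}, it is divisible by $(x+\theta_1)\cdots(x+\theta_k)$. So it is zero for $j<k$, and by \eqref{eq:red}, it equals $Z_g(x)$ for $j=k$.
\end{proof}

\section{Noncrossing Enumeration}

Throughout this section, $W$ is a Coxeter group.

\subsection{The Catalan and parking counts}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:R}, Lemma \ref{lem:periodic}(3), Corollary \ref{cor:leading}, and \eqref{eq:red},
\begin{align*}
R_{e,\w}(q)&=q^{-N}\Phi_w(\nu)=\hbar^kZ_w(\nu)+O(\hbar^{k+1}),\\
\sum_{v\in W}R^{(v)}_{e,\w}(q)&=|W|\cdot[e](wq^{\nu\Omega})=\hbar^k\,\frac{|\Red(w)|}{k!}\,|W|\,\nu^k+O(\hbar^{k+1}).
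\end{align*}
Since $q-1=\hbar+O(\hbar^2)$, both counts follow from \eqref{eq:limit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:allp}]
The eigenvalues of $c$ are $e^{-2\pi ie_j/h}$ \cite[Theorem 4.2]{Spr}. So the $\theta$'s for $c^p$ are the numbers $(pe_j\bmod h)/h$ with $j\in I$, and likewise for $c^d$, with the same set $I$. It remains to check that $|\Red(g)|$ depends only on the cyclic group generated by $g$. This is true of $k$, and by \eqref{eq:red},
\begin{equation}\label{eq:galois}
|W|\cdot|\Red(g)|=\sum_\chi\chi(e)\,a_\chi^k\,\chi(g).
\end{equation}
If $j$ is coprime to the order of $g$, then some Galois automorphism sends $\chi(g)$ to $\chi(g^j)$ for all $\chi$. It fixes the integers in \eqref{eq:galois}, so $|\Red(g^j)|=|\Red(g)|$.
\end{proof}

\subsection{Restriction to reflection subgroups}

\begin{proof}[Proof of Theorem \ref{thm:subgroup}]
Represent $\w$ by a path $\gamma$ that records exactly $\w$ under the rule of Section \ref{sec:reading}. Its $i$th crossing is through the hyperplane of $t_i$. Let $\delta_i$ be the root of this hyperplane that is positive just before the crossing. It is the image of the simple root of $s_i$ under $s_1\cdots s_{i-1}$.

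If $\bu$ has skips $i_1<\dots<i_k$, then $u_{(i_j-1)}=t_{i_1}\cdots t_{i_{j-1}}s_1s_2\cdots s_{i_j-1}$. So $\bu\in\M_{e,\w}$ if and only if
\begin{equation}\label{eq:criterion}
t_{i_1}\cdots t_{i_k}w=e\quad\text{and}\quad t_{i_1}\cdots t_{i_{j-1}}\delta_{i_j}\text{ is positive on $C$ for all }j.
\end{equation}

Suppose that $w\in W'$. Make $W'$ a Coxeter group using the chamber of $W'$ that contains $C$. Then $\gamma$ is also a braid for $W'$. It records a positive word $\w'$, whose letters correspond to the indices $i$ with $t_i\in W'$. A homotopy between $\gamma^m$ and $\ft^p$ in $X$ avoids the hyperplanes of $W'$, so $\w'$ is periodic of slope $\nu$. The number $k$, the eigenvalues of $w$, and criterion \eqref{eq:criterion} are the same for both groups. Hence $\M_{e,\w'}$ is in bijection with $\{\bu\in\M_{e,\w}\mid W_\bu\subseteq W'\}$, and Theorem \ref{thm:main} for $W'$ gives
\[
|\{\bu\in\M_{e,\w}\mid W_\bu\subseteq W'\}|=\frac{|\Red(w)\cap(W')^k|}{k!}\prod_{j=1}^k(\nu+\theta_j).
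\]
If $w\notin W'$, both sides vanish. Now apply M\"obius inversion on the poset of reflection subgroups.
\end{proof}

\subsection{The $q$-count}

\begin{proof}[Proof of Theorem \ref{thm:q}]
Let $P=\prod_i[d_i]_q$. We use that $P\tau=\sum_\chi\Deg_\chi(q)\chi$, where $\Deg_\chi\in\R[q]$ and $\Deg_1=1$ \cite[Chapters 8--9]{GP}. Put $w=c^p$ and $m=h/d$. Grouping the characters by $a_\chi$, we get
\[
q^{-N}P\,\Phi_w(x)=\sum_{a=0}^{2N}b_a\,q^{ax},\qquad b_a\in A,\quad b_{2N}=q^N.
\]
At $x=p/h+j$ for an integer $j\geq0$, this equals $P\cdot R_{e,\bc^{p+jh}}(q)\in\C(q)$. Inverting the Vandermonde matrix $(q^{aj})$ shows that $b_aq^{ap/h}\in\C(q)$ for every $a$. Hence $b_a=0$ unless $m$ divides $a$.

So the sum is $Q(q^{mx})$, where $Q\in A[z]$ depends only on $w$ and has degree $2N/m=dr$. By Theorem \ref{thm:zeros} and the chain rule, $Q$ is divisible by $\prod_j(q^{m\theta_j}z-1)$. Each $m\theta_j$ is an integer, so the quotient $G$ lies in $A[z]$. Setting $x=p/h$ gives the formula. If $d=1$, then $G$ is the constant $q^{N-h\sum_j\theta_j}$. The eigenvalues of $w$ are stable under conjugation, so $h\sum_j\theta_j=hr/2=N$.
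\end{proof}

\subsection{Arbitrary words}

For a reflection $t$ with hyperplane $H$, let $\omega_t=\frac1{2\pi i}d\log\alpha_H$. We write $\int_\gamma\omega_{t_1}\cdots\omega_{t_j}$ for the iterated integral over $0<\sigma_1<\dots<\sigma_j<1$.

\begin{theorem}\label{thm:allwords}
Let $\w$ be any word with product $w$, let $k=\ell_T(w)$, and let $\gamma$ be any path representing $\w$. Then
\[
|\M_{e,\w}|=\sum_{j=0}^k\ \sum_{\substack{t_1,\dots,t_j\in T\\ \ell_T(t_1\cdots t_jw)=k-j}}Z_{t_1\cdots t_jw}(0)\int_\gamma\omega_{t_1}\cdots\omega_{t_j}.
\]
\end{theorem}

\begin{proof}
The monodromy of the Knizhnik--Zamolodchikov form $\hbar\sum_t(1+t)\omega_t$ satisfies \eqref{eq:hecke} \cite[Section 4]{BMR}, so it gives one choice of the isomorphism \eqref{eq:iso}. With this choice, up to a scalar factor congruent to $1$,
\[
T_\w=\sum_{j\geq0}\hbar^j\sum_{t_1,\dots,t_j\in T}\left(\int_\gamma\omega_{t_1}\cdots\omega_{t_j}\right)t_1\cdots t_jw.
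\]
By Corollary \ref{cor:leading}, $\tau(T_{\ft}u)=\hbar^{\ell_T(u)}(Z_u(0)+O(\hbar))$ for all $u\in W$. Substitute into \eqref{eq:R} and take the coefficient of $\hbar^k$.
\end{proof}

\section{Complex Reflection Groups}\label{sec:complex}

\subsection{The canonical trace}

Let $*$ be the conjugate-linear anti-automorphism of $\Hk$ with $q^*=q^{-1}$ and $T_\beta^*=T_\beta^{-1}$. A trace $\tau:\Hk\to A$ is \emph{canonical} if:
\begin{enumerate}
\item[(a)] the form $(a,b)\mapsto\tau(ab)$ has Gram determinant in $A^\times$;
\item[(b)] $\tau$ reduces to $[e]$ at $q=1$;
\item[(c)] $\tau(a^*T_{\ft})=\tau(T_{\ft})\,\tau(a)^*$ for all $a\in\Hk$.
\end{enumerate}
Note that (b) and (c) force $\tau(1)=1$. These are the conditions of \cite{BMM}, specialized to $\Hk$. Their generic, integral form was recently established for all $W$, using the classification and computer calculation \cite{CCPP}. We do not use that result, since we need a different description of $\tau$.

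Call a braid \emph{short} if it is represented by the half-turn $\sigma\mapsto e^{\pi i\sigma}y$ followed by a path in $X$ of length less than $2|y|$.

\begin{proposition}\label{prop:short}
There is exactly one canonical trace on $\Hk$. For every base point $y$, it vanishes on all short braids.
\end{proposition}

We first deduce the remaining results from this.

\begin{proof}[Proof of Proposition \ref{prop:kill} in general]
Let $\zeta=e^{2\pi i\phi}$. Since $0<\phi<1$, the braid $\beta$ is the half-turn, followed by the segment from $-y$ to $\zeta y$, followed by $\zeta\xi$. The segment has length $|1+\zeta|\,|y|$, and $|1+\zeta|<2$. By Lemma \ref{lem:local}(3), we may let the length of $\xi$ tend to $0$ while $|y|$ tends to $|y_0|$. So $\beta$ is freely homotopic to a short braid.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
By Lemma \ref{lem:periodic} and Corollary \ref{cor:leading}, $\tau(T_\beta T_{\ft})=\hbar^kZ_w(\nu)+O(\hbar^{k+1})$. Applying (c) to $a=T_\beta^{-1}$ gives the first claim. For the second, the image $c$ of $\bc$ has eigenvalues $e^{-2\pi ie_j/h}$ \cite[Theorem 4.2]{Spr}, with $0<e_j<h$. Moreover, $|\Red(c^p)|=|\Red(c)|=r!\,h^r/|W|$ by \eqref{eq:galois} and \cite[Section 7]{Bes}. As $|W|=\prod_jd_j$, we get $Z_{c^p}(p/h)=\Cat_p(W)$.
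\end{proof}

\begin{remark}\label{rmk:G5}
Miller's identity reads $\tau(T_\bc^{-p})=q^{-rp}\prod_i\bigl(1-q^{p+(pe_i\bmod h)}\bigr)/[d_i]_q$. Suppose that it holds for all $p\equiv1\bmod h$. Comparing coefficients of $q^{-rp}$ by the Vandermonde argument above, the Schur element of the trivial character must be $\prod_i[d_i]_q$. For the well-generated group $G_5$, the formulas of \cite{Mal97} give $[3]_q^2(1+q^2)(1+q^4)(1+q^6)$, which is not $[6]_q[12]_q$.
\end{remark}

\subsection{A flat connection}

Let $\hbar$ now be a complex number, and $q=e^\hbar$. Take the Hermitian form to be linear in its first argument. For $(x,x')\in X\times X$, let $\Lambda$ be the diagonal operator on $\C[W]$ that multiplies $w$ by $\lambda_w=\langle x,wx'\rangle$. Consider the following system for a $\C[W]$-valued function $F$:
\begin{equation}\label{eq:system}
dF=(d\Lambda)F+\frac{\hbar}{2\pi i}\sum_H\left(\Omega_HF\,d\log\alpha_H(x)+F\Omega_H\,d\log\overline{\alpha_H(x')}\right).
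\end{equation}

This system is flat. Indeed, the two logarithmic parts are Knizhnik--Zamolodchikov forms, which are flat \cite[Section 4]{BMR}, and their coefficients commute. For $t\in W_H\setminus\{e\}$, the function $\lambda_{tw}-\lambda_w$ is a nonzero constant times $\alpha_H(x)\overline{\alpha_{w^{-1}H}(x')}$. So the $(tw,w)$ entry of the total logarithmic part is $\frac{\hbar}{2\pi i}d\log(\lambda_{tw}-\lambda_w)$, and there are no other off-diagonal entries. The remaining curvature terms are the wedge products of these entries with $d(\lambda_{tw}-\lambda_w)$, which vanish.

The system is invariant under $(x,x',F)\mapsto(gx,g'x',gFg'^{-1})$. So it defines a local system on $X/W\times X/W$, and parallel transport gives a right action of $B\times B$ on the fiber $E$ at $(y,y)$.

The first factor acts through $\Hk$. To see this, restrict to a $W_H$-stable disc transverse to $H$, with coordinate $z$. For small $\hbar$ there is a unique fundamental solution $Q(z)z^{\hbar\Omega_H/2\pi i}$ with $Q$ holomorphic and $Q(0)=1$. By uniqueness, $Q$ is $W_H$-equivariant. So a generator of monodromy with image $s$ acts by a conjugate of $s^{-1}q^{\Omega_H/e_H}$, which satisfies \eqref{eq:hecke}. Parallel transport is entire in $\hbar$, so \eqref{eq:hecke} holds for all $\hbar$.

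\subsection{Growth of solutions}

Given a nonzero solution $F$ near $(x,x')$, continue it along the ray $(zx,x')$, $z\geq1$, and define its \emph{order}
\[
o_F(x,x')=\limsup_{z\to+\infty}z^{-1}\log|F(zx,x')|.
\]
The zero solution has order $-\infty$. Orders are invariant under $W\times W$. When $(x,x')$ moves along a path, we continue $F$ along that path.

\begin{lemma}\label{lem:growth}
\leavevmode
\begin{enumerate}
\item The order of $F$ is one of the numbers $\re\lambda_w$. The solutions of order at most $a$ form a subspace of dimension $|\{w\mid\re\lambda_w\leq a\}|$, which depends holomorphically on $\hbar$.
\item The function $o_F$ is continuous. If $x'$ is fixed and $x$ moves along a path of length $l$, then $o_F$ changes by at most $l\,|x'|$.
\item If $x$ moves to $-x$ by a half-turn, then $o_F(x,x')+o_F(-x,x')\geq0$.
\item If $x'$ is fixed, then $o_F$ is convex along any line segment in $X$.
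\end{enumerate}
\end{lemma}

\begin{proof}
(1) On the ray, $dF/dz=(\Lambda+\frac{\hbar\Omega}{2\pi iz})F$. The orders and dimensions are given by Perron's theorem for linear systems whose coefficients tend to a constant matrix \cite[Chapter X]{Har}. For holomorphy, increase $a$ slightly so that it differs from all $\re\lambda_w$. Variation of constants then produces the solutions that are $O(e^{az})$ as fixed points of contractions on some $[z_0,\infty)$. These contractions are holomorphic in $\hbar$, and $z_0$ can be chosen uniformly for bounded $\hbar$.

(2) Along $\sigma\mapsto(zx(\sigma),x'(\sigma))$, the coefficient matrix of \eqref{eq:system} is $z\frac{d}{d\sigma}\Lambda(x(\sigma),x'(\sigma))$ plus a term independent of $z$. Apply Gr\"onwall's inequality in both directions.

(3) The function $z\mapsto F(zx,x')$ is holomorphic and of exponential type on every sector in $|z|\geq1$. By the Phragm\'en--Lindel\"of theorem \cite[Chapter I]{Lev}, its indicator $f(\psi)=o_F(e^{i\psi}x,x')$ is trigonometrically convex. In particular, $f(0)+f(\pi)\geq0$, and the left derivative of $f$ never exceeds the right derivative.

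(4) By (1) and (2), $o_F$ is a continuous selection from the distinct real linear forms $\re\lambda_w$ in $x$. It is therefore locally linear away from the walls $\re\lambda_w=\re\lambda_{w'}$. Near a generic point $x$ of a wall, it is linear, or the maximum or minimum of two such forms. The circle $e^{i\psi}x$ is transverse to the wall, so the last statement in the proof of (3) excludes the minimum. This proves convexity on generic segments, and continuity gives the rest.
\end{proof}

\subsection{Proof of Proposition \ref{prop:short}}

Conditions (a)--(c) are preserved by a change of base point, so it suffices to work with one arbitrary $y$. Rescale so that $|y|=1$. For a unit vector $x\in X$, we have $\re\langle x,wx\rangle\leq1$, with equality only for $w=e$.

\subsubsection*{Construction}
Let $K\subset E$ be the hyperplane of solutions of order less than $1$. Let $L\subset E$ be the line of solutions that have order $-1$ after $x$ makes the half-turn from $y$ to $-y$. By Lemma \ref{lem:growth}(3), $E=L\oplus K$. Let $\Pi$ be the projection onto $L$ along $K$, and set
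\[
\tau'(a)=\operatorname{tr}(\Pi\circ a\mid E)\qquad\text{for }a\in\Hk.
\]
Then $\tau'(1)=1$, and $\tau'(a)=0$ if and only if $La\subseteq K$. By Lemma \ref{lem:growth}(1), $\tau'(a)$ is entire in $\hbar$.

Let $\gamma$ be a braid, represented in the unit sphere. Along $(\gamma,\gamma)$ the possible order $1$ is isolated from the others, and along $(-\gamma,\gamma)$ the same is true of $-1$. By continuity of orders and the homotopy $(e^{i\psi}\gamma,\gamma)$, the element $(\gamma,\gamma)\in B\times B$ preserves $K$ and $L$. So it commutes with $\Pi$. Since $(1,\gamma)$ commutes with $\Hk$, we get $\tau'(T_\gamma^{-1}aT_\gamma)=\tau'(a)$. Thus $\tau'$ is a trace.

\subsubsection*{Short braids and conditions \textup{(b)}, \textup{(c)}}
By Lemma \ref{lem:growth}(2), a short braid carries $L$ to solutions of order less than $-1+2$. So $\tau'$ vanishes on short braids.

For $g\neq e$ we have $|gy+y|<2$. The hyperplanes have real codimension two, so $g$ has a short lift $\gamma_g$. The elements $1$ and $T_{\gamma_g}$ specialize to a basis at $q=1$, so they form a basis of the localization of $\Hk$ at $q=1$. For small $\hbar$, the value $\tau'(a)$ is the coefficient of $1$ in this basis, and hence a rational function of $q$. Being entire in $\hbar$, it lies in $A$. This also proves (b).

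Rotations commute with other paths up to homotopy, so if $\gamma$ is short, then so is $\gamma^{-1}\ft$. The $A$-linear form $a\mapsto\tau'(a^*T_{\ft})^*$ therefore vanishes on every $T_{\gamma_g}$. So it equals $\tau'(T_{\ft})^*\tau'$, which is (c).

\subsubsection*{Condition \textup{(a)}}
Fix $\hbar$, and write $\mu_w(x)=\re\langle x,wy\rangle$. Choose $x_0\in X$ such that the $\mu_w(x_0)$ are distinct and all segments from $x_0$ to the points $\pm wy$ lie in $X$. Identify $E$ with the fiber at $(x_0,y)$ along a fixed path.

Take a solution of order $-1$ at $(-wy,y)$, and continue it along the segment to $(x_0,y)$. Its order is initially $\mu_w$. By convexity, it could change only to a form $\mu_{w'}$ of greater slope, at a point where the two agree. There is no such point, because $\mu_{w'}>\mu_w$ at $-wy$. So its order at $x_0$ is $\mu_w(x_0)$. As $w$ varies, these solutions have distinct orders, and hence form a basis of $E$. Each lies in a translate of $L$ under $B\times\{1\}$. Thus $L$ generates $E$, and by dimension, $E$ is free of rank one over the specialization of $\Hk$ at $q=e^\hbar$.

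Next, any nonzero solution has order $\mu_w$ near $x_0$, for some $w$. By convexity, its order is at least $\mu_w(wy)=1$ at the end of the segment from $x_0$ to $wy$. So some braid moves it out of $K$. Consequently, for any nonzero $a$ in the specialization, there is a braid $\gamma$ with $LaT_\gamma\not\subseteq K$, that is, $\tau'(aT_\gamma)\neq0$. The Gram determinant of $\tau'$ thus has no zeros in $\C^\times$, which is (a).

\subsubsection*{Uniqueness}
We follow the argument of \cite[Proposition 2.2]{BMM}. Let $\tau$ be any canonical trace. By (a), $\tau'(a)=\tau(a\kappa)$ for a central unit $\kappa\in\Hk$. The algebra $\Hk$ splits over $\C(q^{1/m})$ for some $m$ \cite{Mal99}, so $\kappa$ acts on each irreducible representation by a unit of $\C[q^{\pm1/m}]$. By (b), this unit is a power $q^{n_\chi}$.

Extend $*$ to $\widehat\Hk$ by $\hbar^*=-\hbar$. It fixes the primitive central idempotents modulo $\hbar$, and hence fixes them. So $\kappa^*=\kappa^{-1}$. Comparing (c) for the two traces gives $\tau(T_{\ft})\kappa=\tau'(T_{\ft})\kappa^*$. Therefore $\kappa^2$ is a scalar, and all the $n_\chi$ are equal. Finally, $\tau(1)=\tau'(1)=1$ gives $\kappa=1$. \qed

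\end{document}
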